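# Uniform BV bounds for the p-system with relaxation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global entropy solutions of the p-system with relaxation or damping whose total variation is bounded by a constant times that of the data. The constant is independent of time and of the relaxation parameter. Under the subcharacteristic condition, this holds for every convex pressure and all small BV data, with no decay assumption at infinity. It also holds for arbitrarily large BV data when $p=v^{-\gamma}$ and $\gamma$ is close to $1$. Such bounds were known for the isothermal pressure.

## 1. The problem and the results

Consider the Cauchy problem for $U=(v,u)$,
$$v_t-u_x=0,\qquad u_t+p(v)_x=\frac1\tau\,g(v,u),\qquad U(\cdot,0)=U_0\in BV(\mathbb R).\tag{1}$$
Here $p\in C^2$, $p'<0<p''$, $g\in C^1$, and $c=\sqrt{-p'}$ is the sound speed. The main examples are damping, $g=-u$, and the standard relaxation model $g=f(v)-u$ [L, CLL]. The natural stability assumption is the subcharacteristic condition
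$$|g_v|<-c\,g_u .\tag{2}$$
The problem is whether (1) has global entropy solutions satisfying
$$\mathrm{TV}\,U(\cdot,t)\le C\,\mathrm{TV}\,U_0,\qquad C\text{ independent of }t\text{ and }\tau.\tag{3}$$
A dilation of $(x,t)$ removes $\tau$ and preserves total variation. So (3) asks for a global estimate at $\tau=1$ under hypotheses that are invariant under dilation.

### Previous results

* **Isothermal pressure.** For $p=1/v$, bounds uniform in $\tau$ were proved for large data by Luo, Natalini and Yang [LNY] and by Amadori and Guerra [AG]; see also [LT]. They rely on the translation invariance of the shock curves found by Nishida [Ni].
* **Other special fluxes.** Uniform bounds are known for semilinear relaxation [Na, Bi] and for a Temple class model [BS].
* **General pressure, small data.** The theorem of Dafermos and Hsiao [DH] needs a strictly dissipative source, which excludes (1). Dafermos obtained global BV solutions near a constant equilibrium [D1, D2, D3] and for periodic data [D4]. Dafermos and Pan [DP] treated damping with distinct end states, by perturbing the porous-medium profile. This approach controls the variation through integral norms of the perturbation, which are not dilation invariant.
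* **Large data, $\gamma$ near 1.** Nishida and Smoller [NS] treated $g=0$. Ghoshal, Haspot and Jana [GHJ] treated the damped Euler–Poisson system on $[0,T]$, for a range of $\gamma$ depending on $T$. Frid [F] considered periodic data and a source that damps both Riemann invariants, so that $v$ is not conserved.

To my knowledge, (3) was open for general pressures, in particular for $p=v^{-\gamma}$ with any $\gamma>1$, even for small data.

### New results

An *entropy solution* with values in a compact rectangle $\mathcal R$ is a function $U\in C([0,\infty);L^1_{loc})$ that takes the initial data and satisfies
$$\eta(U)_t+\psi(U)_x\le \eta_u(U)\,g(U)/\tau$$
for every $C^2$ entropy pair $(\eta,\psi)$ with $\eta$ convex on $\mathcal R$. The choices $\eta=\pm v,\pm u$ give (1).

**Theorem A (any pressure).** Let $U_e$ be a state at which $g=0$ and (2) holds. There are $\delta,C>0$ with the following property. If $|U_0(-\infty)-U_e|+\mathrm{TV}\,U_0\le\delta$, then for every $\tau>0$ problem (1) has a global entropy solution satisfying (3).

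This covers the damped Euler equations for every $\gamma\ge1$. It also covers inclined shallow water flow, $p=1/(2F^2v^2)$ and $g=1-vu|u|$, near $(1,1)$ for all Froude numbers $F<2$.

**Theorem B (large data).** Let $p=v^{-\gamma}$ and $g=f(v)-u$, where $f\in C^1(0,\infty)$ and $v|f'(v)|<1$. For every $M\ge1$ there are $\gamma_0>1$ and $C$ with the following property. If $1\le\gamma\le\gamma_0$, $1/M\le v_0\le M$ and $\mathrm{TV}\,U_0\le M$, then for every $\tau>0$ problem (1) has a global entropy solution satisfying (3) and $1/C\le v\le C$.

Both follow from one statement. Put
$$v_-=v_0(-\infty),\qquad h(v)=\int_v^{v_-}c,\qquad V_0=\mathrm{TV}\,h(v_0)+\mathrm{TV}\,u_0 .$$
Assume that $I=[-4V_0,4V_0]$ lies in the range of $h$, and let $J=h^{-1}(I)$. We regard $c$ and $g$ also as functions of $h$ and $(h,u)$. Define
$$\omega(J)=\sup_{v\ne w\in J}\left|1+\frac{p(v)-p(w)}{(v-w)\,c(v)\,c(w)}\right| .$$
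This number vanishes for $p=1/v$.

**Theorem C.** For every $N\ge1$ there is $\omega_0(N)>0$ such that the following holds. Suppose that

* (H1) $V_0\le N$, and $1/N\le c\le N$, $0<dc/dh\le N$ on $I$;
* (H2) $-g_u-|g_h|\ge1/N$ and $|g_u|\le N$ on $I\times\mathbb R$;
* (H3) $\omega(J)\le\omega_0(N)$.

Then for every $\tau>0$ problem (1) has a global entropy solution with
$$\mathrm{TV}\,h(v(\cdot,t))\le2V_0,\qquad \mathrm{TV}\,u(\cdot,t)\le10N^2V_0\qquad(t\ge0).$$
Its values lie in $\mathcal R=J\times\{|u-u_*|\le|u_0(-\infty)-u_*|+10N^2V_0\}$, where $u_*$ is the zero of $g(v_-,\cdot)$.

Section 6 deduces Theorems A and B and the zero relaxation limit. Uniqueness is not addressed.

### The method

We start from the key idea of [GHJ, Lemmas 4.1–4.3], which builds on the splitting scheme of [PRV]. The source step translates the velocity at fixed density. Its effect on waves of any size is controlled by the difference of the translations, and this can be combined with the small interaction errors of [NS]. Used with absolute values, the idea gives a bound that grows exponentially in time. We keep track of signs instead.

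The variation of $h$ then grows only when two shocks collide head-on, and only by a small multiple of the product of their strengths. After a collision, the source makes each shock emit rarefaction waves towards the other. Where these rarefactions overlap, the source destroys variation.

The new ingredient is a functional $\Gamma$ that measures this delayed effect. It *increases* at collisions, and on average it can decrease only when variation is destroyed. This bounds the total amount of collisions over all time.

**Conventions.** In Sections 2–5 we assume (H1) and (H2), and take $\tau=1$ and $V_0>0$. Constant data lead to an ODE. Set
$$\Lambda=4N^2,\qquad \varepsilon=N^2\omega(J),\qquad x^\pm=\max(\pm x,0).$$
Constants $C$ depend only on $N$. Both $\varepsilon$ and the time step $\Delta t$ are taken small in terms of $N$.

## 2. Wave estimates

### 2.1 The Riemann problem

Extend $c(h)$ from $I$ to a $C^1$ function on $\mathbb R$ with $c'>0$ and $1/(2N)\le c\le2N$. Extend $v$ and $p$ by $dv=-dh/c$ and $dp=c\,dh$. The solution we construct will not depend on values outside $I$. Define
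$$E(x,y)=\Big(\int_x^y c\,dh\int_x^y\frac{dh}{c}\Big)^{1/2}-(y-x)\quad(x<y),\qquad E(x,y)=0\quad(x\ge y).$$
The square root is the velocity drop across a shock between the levels $x$ and $y$.

**Lemma 1.**

(a) $0\le\partial_yE\le\Lambda$ and $0\le-\partial_xE\le\Lambda$.

(b) $E(x,y)+E(y,w)\le E(x,w)$ for $x\le y\le w$.

(c) $|E(x+t,y+t)-E(x,y)|\le\varepsilon(y-x)^+|t|$ if all four points lie in $I$.

*Proof.* For $x<y$, the shock speed $s=(\int c\big/\int c^{-1})^{1/2}$ lies between $c(x)$ and $c(y)$. Differentiation gives
$$\partial_yE=\frac12\Big(\frac{c(y)}s+\frac s{c(y)}\Big)-1,\qquad-\partial_xE=\frac12\Big(\frac{c(x)}s+\frac s{c(x)}\Big)-1 .$$
This proves (a). It also gives
$$(\partial_x+\partial_y)E=\frac{c(y)-c(x)}{2s}\Big(1-\frac{s^2}{c(x)c(y)}\Big),$$
which proves (c). Part (b) is the Cauchy–Schwarz inequality. ∎

The homogeneous Riemann problem with data $(h_l,u_l)$, $(h_r,u_r)$ is solved by a 1-wave and a 2-wave. If $h_m$ is the middle level, their *strengths* are
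$$a=h_m-h_l,\qquad b=h_m-h_r .$$
Shocks have positive strength and rarefactions have negative strength. The level $h_m$ is determined by
$$u_l-u_r=\Psi(h_m):=a+b+E(h_l,h_m)+E(h_r,h_m).\tag{4}$$
Since $2\le\Psi'\le2+2\Lambda$, we obtain the following signed form of the translation lemma of [GHJ].

**Translation principle.** If $u_l-u_r$ changes by $\delta$ while $h_l,h_r$ are fixed, then $a$ and $b$ both change by the same amount $z=\vartheta\delta$, where $1/(2+2\Lambda)\le\vartheta\le1/2$.

Across the Riemann solution, the variation of $h$ is $|a|+|b|$, and that of $u$ is at most $(1+\Lambda)(|a|+|b|)$. Considering the cases $ab\le0$ and $ab>0$ gives
$$|a|+|b|\le\max(|h_r-h_l|,|u_r-u_l|).\tag{5}$$

We use two further measures of size. First,
$$\langle a\rangle=a+\tfrac12E(h_l,h_m),\qquad\langle b\rangle=b+\tfrac12E(h_r,h_m).$$
Thus $\langle\sigma\rangle=\sigma$ for a rarefaction, and $\sigma\le\langle\sigma\rangle\le(1+\Lambda)\sigma$ for a shock. Second,
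$$d(x)=\min(x,\Delta t)\qquad(x\ge0).$$
The function $d$ is nondecreasing, concave and 1-Lipschitz, and $d(tx)\ge t\,d(x)$ for $0\le t\le1$.

### 2.2 The source step

**Lemma 2.** Let $h_l,h_r\in I$ and $|a|+|b|\le2N$. Replace $u$ by $u+\Delta t\,g(h,u)$ in both states. Let $\bar a,\bar b$ be the new strengths, and put $\bar D=|a|+|b|-|\bar a|-|\bar b|$.

Then $\bar D\ge0$ and $|\bar a-a|=|\bar b-b|\le C\Delta t(|a|+|b|)$. For some $q_0=q_0(N)>0$,
$$\langle a\rangle^+\le e^{C\Delta t}\langle\bar a\rangle^++C\bar D,\tag{6}$$
$$d(b^-)\le e^{C\Delta t+|\bar a|}\,d(\bar b^-)-q_0\Delta t\,\bar a^++C\bar D,\tag{7}$$
$$d(\bar a^-)\,d(\bar b^-)\le C\bar D.\tag{8}$$
The same holds with the two families interchanged.

*Proof.* By (4), $u_l-u_r=(1+e_1)a+(1+e_2)b$ with $e_i\in[0,\Lambda]$. Also $h_l-h_r=b-a$. The mean value theorem and (H2) give
$$g(h_l,u_l)-g(h_r,u_r)=-k_1a-k_2b,\qquad 1/N\le k_i\le(2+\Lambda)N .$$
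By the translation principle,
$$\bar a=(1-q_1\Delta t)a-q_2\Delta t\,b,\qquad\bar b=(1-q_2\Delta t)b-q_1\Delta t\,a,\tag{9}$$
where $q\le q_i\le1/q$ and $q=1/((2+2\Lambda)N)$. Hence
$$\bar a^\pm=(1-q_1\Delta t)a^\pm+q_2\Delta t\,b^\mp-\kappa_1,\qquad\bar b^\pm=(1-q_2\Delta t)b^\pm+q_1\Delta t\,a^\mp-\kappa_2.\tag{10}$$
Here $\kappa_1=\mathbf 1_{ab>0}\min\{(1-q_1\Delta t)|a|,\,q_2\Delta t|b|\}$, and $\kappa_2$ is defined symmetrically. Adding the four identities gives $\bar D=2\kappa_1+2\kappa_2\ge0$.

By (10), $a^+-\bar a^+\le C\Delta t\,\bar a^++2\bar D$. Since $h_l$ is unchanged, $\langle a\rangle^+$ and $\langle\bar a\rangle^+$ are the values of one increasing Lipschitz function at $a^+$ and $\bar a^+$. This gives (6).

For (7), put $q_0=q/(4N)$, $y=q_0\bar a^+\le\frac12$ and $\rho=1-2\Delta t/q\ge\frac12$. From (10) and $a^+\ge\bar a^+-\Delta t\,b^-/q$ we get
$$\bar b^-+\bar D\ge\rho b^-+y\Delta t\ge(1-y)\rho b^-+y\Delta t .$$
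The properties of $d$ now give
$$d(\bar b^-)+\bar D\ge(1-y)\rho\,d(b^-)+y\Delta t .$$
The number $1/((1-y)\rho)$ lies in $[1,4]$ and is at most $e^{|\bar a|+C\Delta t}$. This proves (7).

For (8) we may assume $\bar a,\bar b<0$. By (9), $ab\le0$ would imply $\bar a\bar b\le0$, and $a,b>0$ would imply $\bar a+\bar b>0$. So $a,b<0$, and then $|\bar a|\le|a|$ and $|\bar b|\le|b|$. Therefore $d(\bar a^-)d(\bar b^-)\le\min(|a|,\Delta t|b|)\le C\kappa_1$. ∎

### 2.3 Interactions

Consider three consecutive waves: from left to right, a 2-wave $\beta$, a 1-wave $a$ and a 2-wave $b$. The four levels are
$$h_0,\qquad h_1=h_0-\beta,\qquad h_2=h_1+a,\qquad h_3=h_2-b .$$
Assume $|h_i|\le2V_0$ and $|\beta|+|a|+|b|\le2V_0$. The Riemann problem between the outer states has strengths
$$a^*=a+z,\qquad b^*=\beta+b+z$$
for some $z$. Define
$$D^*=|\beta|+|a|+|b|-|a^*|-|b^*|+2\varepsilon a^+\beta^+ .$$

**Lemma 3.** We have $D^*\ge0$ and $z\le CD^*+\varepsilon|a||\beta|$. Moreover,
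$$(a^*)^-\ge e^{-|\beta|}a^--CD^*,\qquad\langle a^*\rangle^+\ge e^{-|\beta|}\langle a\rangle^+-CD^*,\tag{11}$$
$$(b^*)^-\ge e^{-|a|}\beta^-+b^--CD^*,\qquad\langle b^*\rangle^+\ge e^{-|a|}\langle\beta\rangle^++\langle b\rangle^+-CD^*.\tag{12}$$

*Proof.* **Step 1: the defect $z$.** Put
$$h_\sharp=h_0+a=h_2+\beta,\qquad h_*=h_\sharp+z,\qquad\kappa=\mathbf 1_{\beta b<0}\min(|\beta|,|b|).$$
Equating the incoming and outgoing velocity drops gives
$$2z+E(h_0,h_*)+E(h_3,h_*)=E(h_1,h_0)+E(h_1,h_2)+E(h_3,h_2).\tag{13}$$
Set
$$\xi_1=E(h_1,h_2)-E(h_0,h_\sharp),\qquad\xi_2=E(h_1,h_0)-E(h_2,h_\sharp),\qquad\xi=\xi_1+\xi_2,$$
$$H=E(h_3,h_2)+E(h_2,h_\sharp)-E(h_3,h_\sharp).$$
Then (13) says $\Psi(h_*)-\Psi(h_\sharp)=\xi+H$. So $z=\vartheta(\xi+H)$ with $0<\vartheta\le\frac12$.

By Lemma 1(c), $|\xi_1|\le\varepsilon a^+|\beta|$ and $|\xi_2|\le\varepsilon\beta^+|a|$. If $\beta,b>0$, then $H\le0$ by Lemma 1(b). In all other cases $0\le H\le\Lambda\kappa$ by Lemma 1(a). Thus
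$$z\le\tfrac12\Lambda\kappa+\varepsilon|a||\beta|,\qquad\text{and}\qquad z\ge-\varepsilon|a||\beta|\ \text{ unless }\beta,b>0.\tag{14}$$
Equation (13) also gives
$$\langle b^*\rangle=\langle\beta\rangle+\langle b\rangle+\tfrac12\big(\xi_1+E(h_0,h_\sharp)-E(h_0,h_*)\big)\ge\langle\beta\rangle+\langle b\rangle-\Lambda\varepsilon|a||\beta|-\Lambda^2\kappa.\tag{15}$$
In particular, $\beta,b>0$ implies $b^*>0$.

**Step 2: $D^*\ge\kappa/(2+\Lambda)$.** Write $V_{in}=|\beta|+|a|+|b|$ and $V_{out}=|a^*|+|b^*|$.

*Case $a^*b^*\le0$.* Here $V_{out}=|a-\beta-b|\le V_{in}-2\kappa$.

*Case $a^*,b^*<0$.* Here $V_{out}\le V_{in}-2\kappa-2z$, so we may assume $z<0$. Since $b^*<0$, the waves $\beta,b$ are not both positive. Hence $\xi<0$ and
$$|z|\le\varepsilon|a||\beta|\le\tfrac14\min(|a|,|\beta|).$$
Now $a^*<0$ forces $a<0$, and then $\xi\neq0$ forces $\beta>0$. Next, $b^*<0$ forces $b<-\frac34\beta$. So $\kappa\ge3|z|$, and $V_{out}\le V_{in}-\kappa$.

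*Case $a^*,b^*>0$.* Put $r=a^-+\beta^-+b^-\ge\kappa$. Then $V_{out}=V_{in}-2r+2z$, so we may assume $z>0$. By (13),
$$2z\le\xi+H',\qquad H'=E(h_3,h_2)+E(h_2,h_\sharp)-E(h_3,h_*).$$
There are three possibilities.

* If $\beta b\ge0$, then $H'\le H\le0$.
* If $b>0>\beta$, then $H'=E(h_3,h_2)-E(h_3,h_2+\beta+z)\le\Lambda(|\beta|-z)^+$.
* If $\beta>0>b$, then $E(h_3,h_2)=0$, and Lemma 1(c) gives $E(h_2,h_\sharp)\le E(h_3,h_\sharp+|b|)+\varepsilon\beta|b|$. So $H'\le\Lambda(|b|-z)^++2N\varepsilon r$.

Also $|\xi|\le2\varepsilon a^+\beta^++4N\varepsilon r$. Therefore
$$2z\le\Lambda(r-z)^++2\varepsilon a^+\beta^++6N\varepsilon r .$$
Treating $z\ge r$ and $z<r$ separately, we find
$$2z\le\frac{2\Lambda}{2+\Lambda}\,r+2\varepsilon a^+\beta^++6N\varepsilon r .$$
For small $\varepsilon$ this gives $D^*\ge r/(2+\Lambda)$, which completes Step 2. The stated bound on $z$ now follows from (14).

**Step 3: proof of (11).** If $a<0$, then $(a^*)^-\ge(1-\varepsilon|\beta|)a^--\frac12\Lambda\kappa$ by (14). If $a>0$, Lemma 1(a) gives
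$$\langle a^*\rangle^+\ge\langle a\rangle-\tfrac12|\xi_1|-(1+\Lambda)\min(a,z^-).$$
Unless $\beta,b>0$, we have $z^-\le\varepsilon a|\beta|$. If $\beta,b>0$ and $z<0$, then $b^*>0$, so
$$D^*\ge a-|a+z|-z=2\min(a,z^-).$$
Since $1-C\varepsilon t\ge e^{-t}$ for $0\le t\le2N$, (11) follows.

**Step 4: proof of (12).** Let $(y^*,y_1,y_2)$ be either $(-b^*,-\beta,-b)$ or $(\langle b^*\rangle,\langle\beta\rangle,\langle b\rangle)$. By (14) and (15),
$$y^*\ge\tilde y_1+y_2-C\kappa,\qquad\tilde y_1=y_1-\Lambda\varepsilon|a||y_1| .$$
The number $\tilde y_1$ has the sign of $y_1$. If $\tilde y_1$ and $y_2$ have opposite signs, the smaller of their moduli is at most $C\kappa$. Hence $(y^*)^+\ge\tilde y_1^++y_2^+-C\kappa$. Finally, $\tilde y_1^+\ge e^{-|a|}y_1^+$. ∎

## 3. The scheme and the weights

We use Glimm's scheme [G] on a nonstaggered grid. Let $\lambda=1/(8N)$, $\Delta t=\lambda\Delta x$ and $t_n=n\Delta t$. Node $j$ is the point $j\Delta x$, and cell $j$ is the interval $(j\Delta x,(j+1)\Delta x)$. Let $\theta_0,\theta_1,\dots$ be independent and uniform on $(0,1)$.

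On cell $j$, let $U^0=U_0(j\Delta x+)$ if $|j|\le\Delta x^{-2}$, and let $U^0=U_0(\pm\infty)$ beyond this range. Given $U^n$, perform two steps.

1. **Source.** Replace $u$ by $u+\Delta t\,g$ in each cell. Call the result $\bar U$.
2. **Transport.** On $[t_n,t_{n+1})$, let $U^\Delta$ be the solution of the homogeneous system obtained by solving the Riemann problems of $\bar U$. On cell $j$ set $U^{n+1}=U^\Delta((j+\theta_n)\Delta x,t_{n+1}-)$.

The Riemann fans do not meet, because all speeds are at most $2N$. Let $a_j,b_j$ be the strengths at node $j$; only finitely many are nonzero. Put
$$V=\sum_j(|a_j|+|b_j|).$$
Within one time step, plain, barred and starred quantities refer to $U^n$, $\bar U$ and $U^{n+1}$ respectively. Superscripts $n$ indicate the time level.

By (5), $V^0\le V_0$. We stop the scheme at
$$\nu=\inf\{n:V^n>2V_0\}.$$
For the rest of Sections 3 and 4, let $n<\nu$. Since $h=0$ at the far left and $\bar V\le V\le2V_0$, all states in the Riemann fans of $U^n$ and $\bar U$ satisfy $|h|\le2V_0$.

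**The transport step.** Suppose $\theta_n<\frac12$. Every 1-wave *stays* at its node. The 2-wave $\bar b_j$ splits as $b_j'+\beta_{j+1}$. The piece $b'_j$, with speeds below $\theta_n/\lambda$, stays at node $j$. The faster piece $\beta_{j+1}$ *moves* to node $j+1$. Either piece may be empty, and shocks are never split.

The new waves at node $j$ result from the interaction of $(\beta_j,\bar a_j,b_j')$. Lemma 3 applies and defines $z_j$ and $D_j^*$. Put
$$S=\sum_j\bar a_j^+\beta_j^+,\qquad T=\sum_j|\bar a_j||\beta_j|,\qquad Z=\sum_j|z_j| .$$
The case $\theta_n>\frac12$ is the mirror image under $(x,u)\mapsto(-x,-u)$, which exchanges the families. All definitions below respect this symmetry, so we prove pathwise statements only for $\theta_n<\frac12$.

From now on $\bar D=\sum_j\bar D_j$ and $D^*=\sum_jD_j^*$. With $D=\bar D+D^*\ge0$ we have
$$V^*+D=V+2\varepsilon S.\tag{16}$$
In particular $V^*\le4N$. Our task is to bound the sum of $S$ over all time steps.

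**Lemma 4.** There are functions $W_j^1,W_j^2$ of the configuration, with values in $[0,C]$ when $V\le4N$, such that $|\bar W_j^i-W_j^i|\le C\Delta t$. For $\theta_n<\frac12$ they satisfy
$$W_j^{1*}\le\bar W_j^1-|\beta_j|,\qquad W_j^{2*}\le\bar W_j^2,\qquad W_{j+1}^{2*}\le\bar W_j^2-|\bar a_j|-|\bar a_{j+1}|.\tag{17}$$
The mirror inequalities hold for $\theta_n>\frac12$.

*Proof.* Let $P=\sum_j(a_j+b_j)$, and let $Q=\sum_{j<k}|b_j||a_k|$ be the transversal part of Glimm's potential. Write $[\,\cdot\,]$ for the increment in the transport step. Then
$$[P]=2\sum_jz_j,\qquad D^*\le-[V]+2\varepsilon T .$$
Moving the pieces lowers $Q$ by $T$. The corrections $z_j$ raise it by at most $\bar VZ+Z^2$. Since $Z\le\bar V+V^*\le6N$, we get
$$[Q]\le-T+8NZ .$$
By Lemma 3 there is $C_1=C_1(N)\ge1$ such that
$$Z=2\sum_jz_j^+-\sum_jz_j\le C_1D^*+2\varepsilon T-\tfrac12[P].$$
Therefore $G=2C_1V+P+Q/(8N)$ satisfies
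$$[G]+Z\le\Big(4(C_1+1)\varepsilon-\frac1{8N}\Big)T\le0 .$$
Also $0\le G\le C$. Define
$$W_j^1=\sum_{k\le j}|b_k|+\sum_{k<j}|b_k|+2G,\qquad W_j^2=\sum_{k\ge j}|a_k|+\sum_{k>j}|a_k|+2G .$$
The corrections $z_k$ raise each partial sum by at most $Z$, and the decrease of $2G$ compensates for this. The piece $\beta_j$ leaves the range $k<j$. Moreover $\bar W^2_{j+1}=\bar W^2_j-|\bar a_j|-|\bar a_{j+1}|$. These facts give (17).

In the source step, the strengths change by at most $C\Delta t$ in $\ell^1$. This gives the remaining claim. ∎

## 4. The functional

Let $K\ge1$ and $m,A>0$ be constants to be chosen. Constants $C'$ may depend on $N,K,m,A$. The *mass* of an $i$-wave $\sigma$ at node $j$ is
$$\mu_\sigma=\begin{cases}e^{-KW_j^i}\,\langle\sigma\rangle&\text{for a shock},\\[2pt] A\,e^{-KW_j^i}\,d(|\sigma|)&\text{for a rarefaction}.\end{cases}$$
The weights $e^{-KW^i_j}$ lie in $[w,1]$ for some $w=w(N,K)>0$.

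Call 1-shocks and 2-rarefactions *increasing*, since $h$ increases across them from left to right. Call 2-shocks and 1-rarefactions *decreasing*. Let $L_j$ be the total mass of the increasing waves at node $j$, and $R_j$ that of the decreasing waves. Define
$$\Gamma=B(L,R),\qquad B(L,R)=\sum_{j\le k}e^{-m(k-j)\Delta x}L_jR_k .$$
Then $0\le\Gamma\le C'V$ whenever $V\le4N$. For nonnegative sequences with $L\le L'+e$ and $R\le R'+e$, we have
$$B(L,R)\le B(L',R')+\|e\|_{\ell^1}\big(\|R\|_{\ell^1}+\|L'\|_{\ell^1}\big).\tag{18}$$

Let $\mathbb E_n$ denote expectation over $\theta_n$, given $\theta_0,\dots,\theta_{n-1}$.

**Proposition 5.** The constants $K,m,A$ can be chosen, depending only on $N$, so that
$$\Gamma+w^2\,\mathbb E_nS\le\mathbb E_n\big(\Gamma^*+C'D\big).\tag{19}$$

*Proof.* **Step 1: choice of constants.** Set
$$p_0=\lambda/N,\qquad X=e^{2N+1},\qquad K=1+(1+X)/p_0 .$$
This fixes $w$. In the source step the weights change by a factor of at most $e^{CK\Delta t}$. Choose $C_2=C_2(N,K)>0$ so that $e^{C_2\Delta t}$ bounds the product of this factor and the factor $e^{C\Delta t}$ in (6) and (7). Then set
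$$m=\frac{X\lambda C_2}{p_0},\qquad A=\frac{(1+\Lambda)(2C_2+m/\lambda)}{w\,q_0}.$$
We assume $2C_2\Delta t\le1$.

For a wave $\sigma$ of $\bar U$ at node $j$, let $\bar\mu_\sigma$ be its mass. Put
$$\chi_\sigma=\begin{cases}|\bar a_j|+|\bar a_{j+1}|&\text{for a 2-wave},\\ |\bar b_j|+|\bar b_{j-1}|&\text{for a 1-wave},\end{cases}\qquad\phi_\sigma=\begin{cases}e^{-m\Delta x}&\text{for a shock},\\ e^{C_2\Delta t+\chi_\sigma}&\text{for a rarefaction}.\end{cases}$$

**Step 2: the source step.** Let $\bar\mu_s$ and $\bar\mu_r$ be the masses of the 1-shock and the 2-rarefaction of $\bar U$ at node $j$. Either may be zero. By (6) and (7),
$$L_j\le e^{C_2\Delta t}\bar\mu_s+e^{C_2\Delta t+|\bar a_j|}\bar\mu_r-Awq_0\Delta t\,\bar a_j^++C'\bar D_j .$$
We have $\bar a_j^+\ge\bar\mu_s/(1+\Lambda)$, and
$$e^{C_2\Delta t}-(2C_2+m/\lambda)\Delta t\le1-m\Delta x\le e^{-m\Delta x}.$$
So $L_j\le\sum_\sigma\phi_\sigma\bar\mu_\sigma+C'\bar D_j$, where the sum runs over the increasing waves of $\bar U$ at node $j$. The same holds for $R_j$ and the decreasing waves.

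Let $\mathcal P$ be the set of pairs $(\sigma,\sigma')$ of waves of $\bar U$, with $\sigma$ increasing at a node $j$ and $\sigma'$ decreasing at a node $k\ge j$, *excluding pairs of rarefactions at the same node*. For such a pair put
$$\Pi_{\sigma\sigma'}=e^{-m(k-j)\Delta x}\bar\mu_\sigma\bar\mu_{\sigma'} .$$
By (8), the excluded pairs contribute at most $C'\bar D$. Hence (18) gives
$$\Gamma\le\sum_{\mathcal P}\Pi_{\sigma\sigma'}\,\phi_\sigma\phi_{\sigma'}+C'\bar D.\tag{20}$$

**Step 3: the transport step.** Call a rarefaction *blocked* if a nonempty piece of it moves to a node where a nonempty piece of a rarefaction of the same family stays. Give each piece $\pi$ of a wave $\sigma$ the provisional mass $(|\pi|/|\sigma|)F_\pi\bar\mu_\sigma$, where

* $F_\pi=0$ for the moving piece of a blocked rarefaction;
* $F_\pi=e^{(K-1)\chi_\sigma}$ for the moving piece of an unblocked rarefaction;
* $F_\pi=1$ for all other pieces.

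Place each piece at its new node. Let $\tilde L_j,\tilde R_j$ be the total provisional masses of the increasing and decreasing pieces at node $j$. We claim that
$$\tilde L_j\le L_j^*+C'D_j^*,\qquad\tilde R_j\le R_j^*+C'D_j^*.\tag{21}$$
Take $\theta_n<\frac12$ and check each type of wave at node $j$.

*1-waves.* By (17), the weight grows by a factor of at least $e^{K|\beta_j|}$. This offsets the factor $e^{-|\beta_j|}$ in (11). For rarefactions we also use the properties of $d$.

*2-shocks.* The weight of a staying shock does not decrease. The weight of an arriving wave $\sigma$ grows by a factor of at least $e^{K\chi_\sigma}$, and $\chi_\sigma\ge|\bar a_j|$. So the second inequality in (12) gives the claim.

*2-rarefactions.* By (12),
$$d\big((b_j^*)^-\big)\ge\max\big\{e^{-|\bar a_j|}d(\beta_j^-),\ d((b_j')^-)\big\}-CD_j^* .$$
By the definition of blocking, at most one 2-rarefaction piece at node $j$ has positive provisional mass. The claim follows from (17) and $d(|\pi|)\ge(|\pi|/|\sigma|)\,d(|\sigma|)$.

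This proves (21). By (18),
$$B(\tilde L,\tilde R)\le\Gamma^*+C'D^* .$$

Now expand $B(\tilde L,\tilde R)$ as a sum over pairs of pieces. The pieces of a pair in $\mathcal P$ keep the order $j\le k$. Indeed, all moving pieces go one node in the same direction, and a pair in $\mathcal P$ with $j=k$ consists of two shocks, which can only move apart.

When a rarefaction piece of such a pair moves, the kernel $e^{-m(k-j)\Delta x}$ is multiplied by $e^{m\Delta x}$. When a shock moves, it is multiplied by $e^{-m\Delta x}$. Accordingly, set
$$Y_\sigma=\sum_{\pi\subset\sigma}\frac{|\pi|}{|\sigma|}\,F_\pi\,e^{\iota_\pi m\Delta x},$$
where $\iota_\pi$ is $1$ for a moving rarefaction piece, $-1$ for a moving shock and $0$ for a staying piece. Then a pair in $\mathcal P$ contributes exactly $\Pi_{\sigma\sigma'}Y_\sigma Y_{\sigma'}$.

There are also new pairs. If $\bar a_j>0$ and $\beta_j>0$, these two shocks are now at the same node and contribute at least $w^2\bar a_j\beta_j$. They were not in $\mathcal P$, because the decreasing one was at node $j-1$. All other terms are nonnegative. Therefore
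$$\sum_{\mathcal P}\Pi_{\sigma\sigma'}Y_\sigma Y_{\sigma'}+w^2S\le\Gamma^*+C'D^*.\tag{22}$$

**Step 4: expectation.** The quantities $\mathcal P,\Pi,\phi$ do not depend on $\theta_n$. By (20) and (22), it remains to show that
$$\mathbb E_n(Y_\sigma Y_{\sigma'})\ge\phi_\sigma\phi_{\sigma'}\qquad\text{for }(\sigma,\sigma')\in\mathcal P.\tag{23}$$
For a shock, $Y_\sigma\ge\phi_\sigma$ always.

Let $\sigma$ be a 2-rarefaction at node $j$, and let $h_j$ be the level in cell $j$. The highest speed of $\sigma$ is $c(h_j)$. A 2-rarefaction at node $j+1$ has lowest speed $c(h_j+\bar a_{j+1})$. So $\sigma$ can be blocked only if
$$\lambda c(h_j+\bar a_{j+1})<\theta_n<\lambda c(h_j).$$
The event $\mathcal B_\sigma$ that $\sigma$ is blocked therefore has probability at most $\lambda N|\bar a_{j+1}|\le\chi_\sigma$. Outside this event, $Y_\sigma\ge1$.

On the event $\mathcal E_\sigma=\{\theta_n<p_0\}$, every 2-wave moves entirely. Then no wave of either family is blocked, and
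$$Y_\sigma\ge1+k_\sigma,\qquad k_\sigma:=m\Delta x+(K-1)\chi_\sigma .$$
The same statements hold for a 1-rarefaction, with $\mathcal E_\sigma=\{\theta_n>1-p_0\}$. The choice of $K$ and $m$ gives
$$p_0k_\sigma-\chi_\sigma=X(C_2\Delta t+\chi_\sigma)=X\log\phi_\sigma .$$
Note that $e^y\le1+Xy$ for $0\le y\le2N+1$. Hence every rarefaction satisfies
$$\mathbb E_nY_\sigma\ge1+X\log\phi_\sigma\ge\phi_\sigma .$$
This proves (23) when at least one of the two waves is a shock.

If both are rarefactions, then pointwise
$$Y_\sigma Y_{\sigma'}\ge1+k_\sigma\mathbf 1_{\mathcal E_\sigma}+k_{\sigma'}\mathbf 1_{\mathcal E_{\sigma'}}-\mathbf 1_{\mathcal B_\sigma}-\mathbf 1_{\mathcal B_{\sigma'}} .$$
Indeed, if either wave is blocked, neither event $\mathcal E$ occurs and the right side is at most $0$. Otherwise we multiply the two lower bounds. Taking expectations,
$$\mathbb E_n(Y_\sigma Y_{\sigma'})\ge1+X\log(\phi_\sigma\phi_{\sigma'}).$$
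The two waves belong to different families, so $\chi_\sigma+\chi_{\sigma'}\le\bar V\le2N$. Thus $\log(\phi_\sigma\phi_{\sigma'})\le2N+1$, and (23) follows. ∎

## 5. Proof of Theorem C

**The variation bound.** Let $S_k,D_k$ be the values of $S,D$ in step $k$, and put $\Sigma_n=\sum_{k<n\wedge\nu}S_k$. By (16),
$$V^{n\wedge\nu}+\sum_{k<n\wedge\nu}D_k\le V_0+2\varepsilon\Sigma_n.\tag{24}$$
The event $\{k<\nu\}$ is determined by $\theta_0,\dots,\theta_{k-1}$. Multiply (19) at step $k$ by its indicator, take expectations and sum over $k<n$. Using $0\le\Gamma\le C'V$ and (24), we get
$$\mathbb E\Sigma_n\le C_3\,\mathbb E\Big(V^{n\wedge\nu}+\sum_{k<n\wedge\nu}D_k\Big)\le C_3\big(V_0+2\varepsilon\,\mathbb E\Sigma_n\big).$$
Here $C_3$ depends only on $N$, and not on $\varepsilon$, $n$ or $\Delta x$.

Choose $\omega_0(N)$ so that $\varepsilon$ meets the earlier smallness requirements and $\varepsilon\le1/(16C_3)$. Each $\Sigma_n$ is bounded, so we may absorb the last term. Letting $n\to\infty$ gives
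$$\mathbb E\Sigma_\infty\le2C_3V_0 .$$
If $\nu<\infty$, then $2\varepsilon\Sigma_\infty>V_0$ by (24). By Markov's inequality this has probability at most $4\varepsilon C_3\le\frac14$. Thus, for every small $\Delta x$,
$$\mathbb P\big(V^n\le2V_0\text{ for all }n\big)\ge\tfrac34.\tag{25}$$

On this event, $U^\Delta$ satisfies the variation bounds of the theorem for all time, since $2(1+\Lambda)\le10N^2$. The velocity at the far left evolves by $u\mapsto u+\Delta t\,g(v_-,u)$, which does not increase $|u-u_*|$. So $U^\Delta$ takes values in $\mathcal R$. Each step changes it by $O(\Delta t)$ in $L^1_{loc}$, so for every $\ell>0$,
$$\|U^\Delta(t)-U^\Delta(s)\|_{L^1(-\ell,\ell)}=O(|t-s|+\Delta t).\tag{26}$$

**Consistency.** This is Glimm's argument, applied to the stopped scheme. Fix a convex entropy pair on $\mathcal R$ and a test function $0\le\varphi\in C_c^1(\mathbb R\times[0,\infty))$. Define the sampling errors
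$$\mathcal J_n=\mathbf 1_{n<\nu}\int\big[\eta(U^{n+1})-\eta(U^\Delta(x,t_{n+1}-))\big]\varphi(x,t_{n+1})\,dx .$$
Replacing $\varphi$ on each cell by its value at the left endpoint changes $\mathcal J_n$ by $O(\Delta x^2)$. The resulting term is $O(\Delta x)$ and has conditional mean zero. Only $O(1/\Delta x)$ terms are nonzero. Hence
$$\mathbb E\Big(\sum_n\mathcal J_n\Big)^2=O(\Delta x).\tag{27}$$

The Riemann solutions satisfy the entropy inequality, whatever their size. This is because the shock speed is monotone along each shock curve, and the arc between two states of $\mathcal R$ stays in $\mathcal R$; see [D5, Chapter 8]. Summing over the time strips gives, on $\{\nu=\infty\}$,
$$\iint\big(\eta(U^\Delta)\varphi_t+\psi(U^\Delta)\varphi_x\big)+\int\eta(U^0)\varphi(\cdot,0)+\sum_n\Delta t\int(\eta_ug)(U^n)\,\varphi(\cdot,t_n)\ge-\sum_n\mathcal J_n-O(\Delta t).\tag{28}$$

Choose a countable family of triples $(\eta,\psi,\varphi)$ that is $C^1$-dense among those with $\varphi$ supported in any given bounded box. By (25) and (27), there are meshes $\Delta x_k\to0$ and sampling sequences for which $\nu=\infty$ and $|\sum_n\mathcal J_n|\le1/k$ for the first $k$ triples.

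By Helly's theorem and (26), a subsequence converges in $L^1_{loc}$, locally uniformly in time. The limit $U$ lies in $C([0,\infty);L^1_{loc})$, takes the data $U_0$ and satisfies the stated bounds. Passing to the limit in (28) and using density shows that $U$ is an entropy solution for $\tau=1$.

For general $\tau$, apply this result to the data $U_0(\tau x)$, which satisfy the same hypotheses. Then $U(x/\tau,t/\tau)$ is the required solution. ∎

## 6. Consequences

**Proof of Theorem A.** Write $U_e=(v_e,u_e)$. Choose $\zeta\in C^1(\mathbb R)$ with $0\le\zeta'\le1$, equal to the identity near $u_e$, and with values in a small neighbourhood of $u_e$. Replace $g$ by
$$\tilde g(v,u)=g(v,\zeta(u))+g_u(U_e)\,(u-\zeta(u)).$$
Since $g_h=-g_v/c$, condition (2) gives (H2) for $v$ near $v_e$ and all $u$. Thus (H1) and (H2) hold with a fixed $N$ for all small $\delta$.

As $\delta\to0$, the interval $J$ shrinks to $v_e$, so $\omega(J)\to0$. Hence Theorem C applies and gives (3). The rectangle $\mathcal R$ lies within $O(\delta)$ of $U_e$, where $\tilde g=g$. ∎

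**Proof of Theorem B.** For $1\le\gamma\le2$ we have $V_0\le M_1$, where $M_1$ depends only on $M$. Let
$$J_1=\big[M^{-1}e^{-4M_1-1},\ Me^{4M_1+1}\big].$$
As $\gamma\to1$, we have $v^{-\gamma}\to1/v$ in $C^2(J_1)$. Also $h\to\log(v_-/v)$ on $J_1$, uniformly for $v_-\in[1/M,M]$.

So for $\gamma$ near $1$ we have $J\subset J_1$, and (H1) and (H2) hold with $N$ depending only on $M$ and $f$. Moreover $\omega(J_1)\to0$, because $\omega$ vanishes for $p=1/v$. Theorem C applies, and $h$ is uniformly bi-Lipschitz on $J_1$. ∎

**Corollary D (zero relaxation limit).** Let $g=f(v)-u$, and let $U^\tau$ be the solutions of Theorem A or B with fixed data. Then for all $t,\ell>0$,
$$\|(u^\tau-f(v^\tau))(t)\|_{L^1(-\ell,\ell)}\le e^{-t/\tau}\|u_0-f(v_0)\|_{L^1(-\ell,\ell)}+C\tau\,\mathrm{TV}\,U_0 .$$
As $\tau\to0$, a subsequence of $v^\tau$ converges in $C([0,T];L^1_{loc})$, for every $T$, to a BV weak solution of $v_t-f(v)_x=0$ with data $v_0$.

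In the setting of Theorem A, suppose also that $p$ and $f$ are smooth, $f''(v_e)\ne0$ and $\delta$ is small enough. Then the whole family converges to the Kruzhkov solution.

*Proof.* From $v_t=u_x$ and (3),
$$\|v^\tau(t)-v^\tau(s)\|_{L^1}\le C|t-s|\,\mathrm{TV}\,U_0 .$$
Dropping the superscript, Duhamel's formula gives the identity of measures
$$u(t)-f(v(t))=e^{-t/\tau}\big(u_0-f(v(t))\big)+\int_0^te^{-(t-s)/\tau}\Big(\frac{f(v(s))-f(v(t))}{\tau}-p(v(s))_x\Big)ds .$$
These two facts and (3) give the estimate. Helly's theorem then gives the convergence to a weak solution.

For the last claim we use the entropy extension of [CLL]. Near $U_e$, solve $\eta_{vv}=c^2\eta_{uu}$ with $\eta=v^2/2$ and $\eta_u=0$ on the noncharacteristic curve $u=f(v)$. On this curve,
$$\eta_{uv}=-f'\eta_{uu},\qquad(c^2-f'^2)\,\eta_{uu}=1 .$$
So near $U_e$ the entropy $\eta$ is strictly convex and $\eta_ug\le0$. Hence the limit satisfies the entropy inequality for $v^2/2$.

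The entropy production of a BV solution is concentrated on its jumps. For a strictly convex or concave flux, its sign at a jump is the same for all strictly convex entropies. The limit is therefore the Kruzhkov solution, which is unique. ∎
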